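\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\HH}{\mathbf H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\title{Lengths of closed geodesics and the orthospectrum}
\author{Claude}
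\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the unmarked length spectrum of a compact oriented hyperbolic surface with geodesic boundary determines its orthospectrum, with multiplicities. It also determines the genus and the lengths of the boundary components. Equivalently, all of these are determined by the resonances of the complete surface obtained by attaching funnels.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the theorem}

Let $N$ be a compact, connected, oriented hyperbolic surface whose boundary is non-empty and geodesic. Two lists of lengths are attached to $N$: those of its closed geodesics, and those of the geodesic arcs which are perpendicular to $\partial N$ at both ends. It is known that the second list does not determine the first. In this article we show that the first determines the second.

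\subsection{Two spectra}

\begin{definition}
The \emph{length spectrum} of $N$ is the multiset of lengths of its primitive oriented closed geodesics. An \emph{orthogeodesic} is a geodesic arc in $N$ which meets $\partial N$ perpendicularly at both endpoints. The \emph{orthospectrum} is the multiset of lengths of the oriented orthogeodesics.
\end{definition}

Both spectra are unmarked. In particular, the lengths of the boundary components occur in the length spectrum, but we are not told which entries they are.

The orthospectrum was introduced by Basmajian \cite{Basmajian}, who expressed the total length of $\partial N$ as a sum over it. Bridgeman \cite{Bridgeman} did the same for the area. Its rigidity was taken up by Masai and McShane \cite{MasaiMcShane}. They proved that only finitely many hyperbolic structures on a surface share an orthospectrum, but that the orthospectrum does not determine the length of the shortest closed geodesic. Le Quellec \cite{LeQuellec} then showed that a generic hyperbolic structure is determined by its orthospectrum.

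The length spectrum is usually studied through the complete surface $X$ obtained by attaching a funnel to each component of $\partial N$. The surfaces $X$ which arise are the non-elementary convex cocompact surfaces of infinite area, also called Schottky surfaces. Building on work of Guillop\'e and Zworski \cite{GZ} and of Patterson and Perry \cite{PP}, Borthwick, Judge and Perry \cite{BJP} proved that the resonances of $X$ determine the length spectrum and the Euler characteristic, and conversely. They also proved that the length spectrum alone determines the Euler characteristic, and the surface itself, up to finitely many possibilities. One cannot expect it to determine the surface, because of Sunada's construction \cite{Sunada}.

These results leave open whether the length spectrum determines the orthospectrum. Here is our main theorem.

\begin{theorem}[Theorems \ref{thm:boundary} and \ref{thm:ortho}]\label{thm:main}
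Let $N$ and $N'$ be compact, connected, oriented hyperbolic surfaces with non-empty geodesic boundary. If they have the same length spectrum, then:
\begin{enumerate}
\item[(a)] they are homeomorphic, and they have the same multiset of boundary lengths;
\item[(b)] they have the same orthospectrum.
\end{enumerate}
\end{theorem}

No genericity is assumed, and either spectrum may have multiplicities.

\begin{example}
Every orthogeodesic has exactly $m$ lifts to a cover of degree $m$, so all covers of $N$ of a given degree have the same orthospectrum. A pair of pants has one cyclic triple cover of genus zero with five boundary components, and another of genus one with three. Thus the conclusion of (b) implies neither the conclusion of (a) nor the hypothesis.
\end{example}

We record two consequences. The first follows from Theorem \ref{thm:main} and the results of \cite{BJP} just recalled.

\begin{corollary}
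Two Schottky surfaces have the same resonances, with multiplicities, if and only if they have the same length spectrum. In that case they have the same genus and the same number of funnels, and their convex cores have the same boundary lengths and the same orthospectrum.
\end{corollary}

For the second, recall that a pair of pants is determined by its boundary lengths, and that isospectral one-holed tori are isometric by a theorem of Buser and Semmler \cite{BuserSemmler}.

\begin{corollary}
If $N$ is a pair of pants or a one-holed torus, then every $N'$ as in Theorem \ref{thm:main} with the same length spectrum is isometric to $N$.
\end{corollary}

\subsection{A Fredholm determinant}

Knowing the length spectrum is the same as knowing the Selberg zeta function
\[
Z(s)=\prod_{\gamma}\prod_{k\geq 0}\bigl(1-e^{-(s+k)\ell(\gamma)}\bigr)\qquad(\re s>1),
\]
where $\gamma$ runs over the primitive oriented closed geodesics. It extends to an entire function. We will find the orthogeodesics in its behavior far out on the negative real axis.

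Write $\chi$ for the Euler characteristic of $N$ and $L_1,\dots,L_b$ for its boundary lengths. Set
\[
Z_\partial(s)=\prod_{j=1}^b\prod_{k\geq 0}\bigl(1-e^{-(s+k)L_j}\bigr)^2 .
\]
Let $G$ be the Weierstrass product of genus two with a zero of order $2k+1$ at $-k$ for each integer $k\geq 0$. In Section \ref{sec:operator} we write down a trace class operator $K(s)$ on $L^2(\partial N)$. It is a sum of elementary integral operators, one for each orthogeodesic.

\begin{theorem}[Theorem \ref{thm:functional}]\label{thm:functional-intro}
There is a polynomial $Q$ such that, for $\re s>1$,
\[
Z(1-s)=e^{Q(s)}\left(\frac{G(1-s)}{G(s)}\right)^{-\chi}\frac{Z(s)}{Z_\partial(s)}\,\det\bigl(1+\cos(\pi s)K(s)\bigr).
\]
\end{theorem}

This is an explicit form of the functional equation provided by \cite{GZ,PP,BJP}. At half-integers the determinant equals $1$, and what remains is, up to the exponential factor, Guillarmou's formula \cite{Guillarmou} for the determinants of the conformal powers of the Laplacian on the boundary. The appearance of orthogeodesics is analogous to the appearance of sojourn times in the scattering matrix of a surface with cusps \cite{Guillemin}.

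The factors in Theorem \ref{thm:functional-intro} can be separated from one another. The forced zeros at the integers give $\chi$. The values at the half-integers then give $Z_\partial$. Finally, the periodicity of $\cos(\pi s)$ lets us recover each of the traces $\tr K(s)^n$.

\subsection{Counting orthogeodesics}

The main difficulty comes after this. The trace $\tr K(s)^n$ is a sum over closed chains of $n$ orthogeodesics, and each chain has a weight which depends on where its feet lie on $\partial N$. Different chains may have the same total length, so the weights hide the multiplicities that we want.

We resolve this using $n=2$. The chains of total length $T$ contribute the Laplace transform of a function $J_{2,T}(t)$, defined for $t>T$. We continue this function analytically to $t=0$. An orthogeodesic followed immediately by its own reverse produces a singularity of size $t^{-2}$ there, with a coefficient depending only on $T$. We prove that all other chains together produce something smaller. So the coefficient of $t^{-2}$ counts the orthogeodesics of length $T/2$. The continuation uses the classical method of transporting vanishing cycles (see \cite{AGV}), applied to an explicit pencil of elliptic curves.

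\begin{remark}
We do not treat surfaces with cusps. Also, commensurable surfaces of equal area have the same orthospectrum, so part (b) is consistent with the possibility that isospectral surfaces with boundary are always commensurable. We do not prove that stronger statement.
\end{remark}

\subsection{Organization}

In Section \ref{sec:operator} we define $K(s)$ and compute the traces of its powers. The functional equation is proved in Section \ref{sec:functional}. In Section \ref{sec:separation} we separate its factors and deduce Theorem \ref{thm:main}(a). Section \ref{sec:counting} contains the analysis at $t=0$ and the proof of Theorem \ref{thm:main}(b). Two Fourier transforms are computed in Appendix \ref{app:fourier}.

\subsection{Conventions}

We write $X=\Gamma\backslash\HH^2$ with $\Gamma\subset\mathrm{PSL}_2(\R)$. Every non-trivial element of $\Gamma$ is hyperbolic. We give $\partial N$ the boundary orientation. If $p$ lies on $\partial N$, or on a lift of $\partial N$, and $x\in\R$, then $p+x$ is the point at signed distance $x$ from $p$ along the boundary.

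The set of oriented orthogeodesics is $\cO$. An element $o\in\cO$ runs from $o^-$ to $o^+$, its length is $\ell(o)$, and its reverse is $\bar o$. Note that $o$ is determined by $o^-$. We write $d>0$ for the least length of an orthogeodesic.

For meromorphic functions, $f\doteq g$ means that $f/g$ is the exponential of a polynomial. Objects attached to $N'$ carry a prime. The letter $C$ without a subscript denotes a constant which may change from line to line.

\section{An explicit operator on the boundary}\label{sec:operator}

In this section we construct $K(s)$ out of the shadows that Basmajian used in \cite{Basmajian}. We then show that $\tr K(s)^n$ is the Laplace transform of a piecewise analytic function (Proposition \ref{prop:traces}).

For $\ell>0$ define $\varphi_\ell:\R\to\R$ and $h_\ell>0$ by
\[
\tanh\frac{\varphi_\ell(x)}{2}=e^{-\ell}\tanh\frac x2,\qquad \tanh\frac{h_\ell}{2}=e^{-\ell}.
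\]
Thus $\varphi_\ell$ is an odd increasing diffeomorphism onto $(-h_\ell,h_\ell)$, and $\cosh h_\ell=\coth\ell$, $\sinh h_\ell=1/\sinh \ell$. Put $q_\ell=\varphi_\ell'$ and $\rho_\ell=-\log q_\ell$. If $a=e^{-\ell}$ and $\xi=\tanh(x/2)$, then differentiation gives
\begin{equation}\label{eqn:q}
q_\ell(x)=\frac{a(1-\xi^2)}{1-a^2\xi^2}=\frac{1}{\cosh\ell+\sinh\ell\cosh x}=\cosh\ell-\sinh\ell\cosh\varphi_\ell(x).
\end{equation}
For $o\in\cO$ we abbreviate $\varphi_{\ell(o)}$ to $\varphi_o$, and likewise for $q$, $\rho$ and $h$.

Let $\widetilde N\subset\HH^2$ be the universal cover of $N$. By a \emph{line} we mean a component of $\partial\widetilde N$. A line $\lambda$ cuts the circle at infinity into two open arcs. The \emph{outer arc} $I_\lambda$ bounds the half-plane which is disjoint from $\widetilde N$, and the other one is the \emph{inner arc}. Orthogonal projection identifies each of them with $\lambda$. Distinct lines are at distance at least $d$, so the outer arcs have pairwise disjoint closures. If $\lambda'\neq\lambda$, then the projection of $I_{\lambda'}$ to $\lambda$ is called the \emph{shadow} of $\lambda'$ on $\lambda$.

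\begin{lemma}\label{lemma:shadows}
\leavevmode
\begin{enumerate}
\item[(a)] Suppose that the common perpendicular of two lines runs from $p\in\lambda$ to $p'\in\lambda'$ and has length $\ell$. Then the point of $I_{\lambda'}$ lying over $p'+x$ projects to $p-\varphi_\ell(x)\in\lambda$. In particular, the shadow is the interval with center $p$ and radius $h_\ell$.
\item[(b)] The shadows on a given line have pairwise disjoint closures.
\item[(c)] The sum $\sum_{o\in\cO}e^{-\ell(o)}$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
In the upper half-plane, take $\lambda$ and $\lambda'$ to be the semicircles centered at $0$ with radii $1$ and $e^{-\ell}$. The real point $R\tanh(x/2)$ projects to the point at signed distance $x$ from the top of the semicircle of radius $R$. The boundary orientations of $\lambda$ and $\lambda'$ run in opposite directions. This gives (a).

Part (b) holds because the outer arcs have disjoint closures. It follows that the intervals $o^-+(-h_o,h_o)$, for $o\in\cO$, are embedded in $\partial N$ and are pairwise disjoint. Since $h_\ell\geq 2e^{-\ell}$, we get (c).
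\end{proof}

For $\re s>1$ and $f\in L^2(\partial N)$, define $\Phi(s)f$ on the shadow of $o$ by
\[
(\Phi(s)f)\bigl(o^--\varphi_o(x)\bigr)=q_o(x)^{s-1}f(o^++x)\qquad(x\in\R),
\]
and let it be zero off the shadows. Let $\cC$ be convolution, along each boundary component, with the function
\[
k(x)=\frac{1}{2\pi\cosh(x/2)} .
\]
The kernel of $\cC$ is $\kappa(z,u)=\sum_\tau k(\tau)$, summed over the real numbers $\tau$ such that $z=u+\tau$. This sum is empty when $z$ and $u$ lie on different components. By Lemma \ref{lemma:fourier}, the eigenvalues of $\cC$ on the $j$-th component are $1/\cosh(\pi\omega)$ for $\omega\in(2\pi/L_j)\Z$. So $\cC$ is of trace class.

\begin{definition}
For $\re s>1$ we set $K(s)=\cC\,\Phi(s)$ and $D(s)=\det\bigl(1+\cos(\pi s)K(s)\bigr)$.
\end{definition}

Explicitly,
\begin{equation}\label{eqn:K}
K(s)f(z)=\sum_{o\in\cO}\int_\R\kappa\bigl(z,o^--\varphi_o(x)\bigr)\,q_o(x)^s f(o^++x)\,dx.
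\end{equation}

\begin{lemma}\label{lemma:norm}
The family $K(s)$ is holomorphic on $\re s>1$, and its trace norm is at most $Ce^{-d\re s}$. In particular, $D(s)\to1$ as $s\to+\infty$ along the real axis.
\end{lemma}

\begin{proof}
By \eqref{eqn:q} we have $q_o\leq e^{-d}$ and $q_o(x)\leq Ce^{-\ell(o)-|x|}$, uniformly in $o$. With $\sigma=\re s$, Lemma \ref{lemma:shadows}(c) gives
\[
\|\Phi(s)f\|^2=\sum_o\int_\R q_o(x)^{2\sigma-1}|f(o^++x)|^2\,dx\leq Ce^{-(2\sigma-2)d}\|f\|^2 .
\]
The family $\Phi(s)$ is locally bounded and weakly holomorphic, hence holomorphic. Now multiply by $\cC$.
\end{proof}

Given $o_1,\dots,o_n\in\cO$, with indices read modulo $n$, define a function on $\R^n$ by
\begin{equation}\label{eqn:F}
F_{o_1,\dots,o_n}(x)=\prod_{i=1}^n\kappa\bigl(o_i^++x_i,\ o_{i+1}^--\varphi_{o_{i+1}}(x_{i+1})\bigr).
\end{equation}
It is bounded and non-negative. It is also real analytic, because $k$ is holomorphic and decays exponentially in a strip around $\R$. For $T>0$, push the measure $F_{o_1,\dots,o_n}(x)\,dx$ forward under $t=\sum_i\rho_{o_i}(x_i)$, and sum over all tuples with $\sum_i\ell(o_i)=T$. We write $J_{n,T}(t)\,dt$ for the resulting measure on $(T,\infty)$. By Lemma \ref{lemma:shadows}(c), only finitely many tuples, of any size, have total length below a given bound.

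\begin{proposition}\label{prop:traces}
\leavevmode
\begin{enumerate}
\item[(a)] The function $J_{n,T}(t)$ is the product of $(t-T)^{n/2-1}$ and a function which is real analytic on a neighborhood of $[T,\infty)$.
\item[(b)] For $\re s>1$ we have the absolutely convergent expansion
\[
\tr K(s)^n=\sum_T\int_T^\infty e^{-st}J_{n,T}(t)\,dt .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The function $\rho_\ell$ is even and proper. Its only critical point is a non-degenerate minimum at $0$, with value $\ell$. So $v=\sgn(x)\sqrt{\rho_\ell(x)-\ell}$ is a real analytic coordinate on all of $\R$. In these coordinates $t=T+|v|^2$, and $F_{o_1,\dots,o_n}(x)\,dx=H(v)\,dv$ with $H$ real analytic. The density of the pushforward is
\begin{equation}\label{eqn:spherical}
\frac12(t-T)^{n/2-1}\int_{S^{n-1}}H\bigl(\sqrt{t-T}\,\nu\bigr)\,d\nu .
\end{equation}
The integral is an even analytic function of $\sqrt{t-T}$. This proves (a).

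The bounds on $q_o$ in the proof of Lemma \ref{lemma:norm} show that the operator \eqref{eqn:K} has a continuous kernel on $\partial N\times\partial N$. It is also of trace class, so the traces of its powers are the integrals of their kernels over the diagonal. Thus
\[
\tr K(s)^n=\sum_{o_1,\dots,o_n}\int_{\R^n}F_{o_1,\dots,o_n}(x)\prod_i q_{o_i}(x_i)^s\,dx,
\]
which is (b).
\end{proof}

\section{The functional equation}\label{sec:functional}

This section proves the following restatement of Theorem \ref{thm:functional-intro}.

\begin{theorem}\label{thm:functional}
On $\re s>1$ we have
\[
\frac{Z(1-s)}{Z(s)}\doteq\left(\frac{G(1-s)}{G(s)}\right)^{-\chi}\frac{D(s)}{Z_\partial(s)} .
\]
\end{theorem}

We first recall what we need from scattering theory. A general reference is \cite{Borthwick}. Let $Y$ be the disjoint union of the funnels of $X$, with the Dirichlet condition on $\partial N$. The metric on a funnel is $dr^2+\cosh^2r\,dx^2$. We use the boundary defining function $\varrho=2e^{-r}$, which identifies the boundary at infinity isometrically with $\partial N$.

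The resolvents $(\Delta-s(1-s))^{-1}$ of $X$ and $Y$ continue meromorphically in $s$, and their poles are the resonances. Let $P_X$ and $P_Y$ be the Weierstrass products of genus two over the resonances, with multiplicity. Let $S_X(s)$ and $S_Y(s)$ be the scattering operators, acting on $C^\infty(\partial N)$. Off the diagonal, their kernels are the boundary values of $(2s-1)(\varrho\varrho')^{-s}$ times the resolvent kernels.

\begin{theorem}[Guillop\'e--Zworski, Patterson--Perry, Borthwick--Judge--Perry]\label{thm:quoted}
\leavevmode
\begin{enumerate}
\item[(a)] $Z(s)\doteq G(s)^{-\chi}P_X(s)$.
\item[(b)] The resonances of the $j$-th Dirichlet funnel are the points $-(2k+1)+2\pi im/L_j$, for integers $k\geq0$ and $m$. Each has multiplicity two.
\item[(c)] The operator $S_X(s)-S_Y(s)$ is smoothing, and
\[
\det\bigl(S_Y(s)^{-1}S_X(s)\bigr)\doteq\frac{P_X(1-s)}{P_X(s)}\cdot\frac{P_Y(s)}{P_Y(1-s)} .
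\]
\end{enumerate}
\end{theorem}

Part (a) is in \cite{PP} and \cite[Theorem 4.1]{BJP}. Parts (b) and (c) are in \cite{GZ}. Our task is to compute the determinant in (c).

\begin{lemma}\label{lemma:scattering}
For $\re s>1$, outside a discrete set,
\[
S_Y(s)^{-1}S_X(s)=\bigl(1-\cos(\pi s)\,\cC\bigr)^{-1}\bigl(1+\cos(\pi s)K(s)\bigr).
\]
\end{lemma}

\begin{proof}
We use the method of images. The scattering kernel of the upper half-plane is $c(s)|w-w'|^{-2s}$, for a meromorphic function $c\not\equiv 0$. In other boundary coordinates $x$ and $y$ it is multiplied by $|dw/dx|^s|dw'/dy|^s$.

Normalize a line $\lambda$ to be the imaginary axis, with $I_\lambda=(0,\infty)$, and let $w=e^x$. If $w'=e^y$ lies in $I_\lambda$, then the kernel is
\[
c(s)\,\Bigl|2\sinh\frac{x-y}2\Bigr|^{-2s}.
\]
If $w'=-e^{u}$ lies in the inner arc, and $u$ is a function of the coordinate $y$, then it is
\begin{equation}\label{eqn:inner-kernel}
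c(s)\,\Bigl|\frac{du}{dy}\Bigr|^s\Bigl(2\cosh\frac{x-u}2\Bigr)^{-2s}.
\end{equation}
Let $A$ and $B$ be the operators of convolution along $\partial N$ with $|2\sinh(x/2)|^{-2s}$ and $(2\cosh(x/2))^{-2s}$. The operator $A$ is defined by continuation from $0<\re s<1/2$.

The resolvent kernel of a Dirichlet funnel is the sum of the resolvent kernel of $\HH^2$ over the stabilizer of $\lambda$, minus the reflection of that sum in $\lambda$. Hence $S_Y=c(s)(A-B)$.

For $\re s>1$, the resolvent kernel of $X$ is the sum of that of $\HH^2$ over $\Gamma$. This sum unfolds an integral over the boundary of $X$ into an integral over all of the outer arcs. The arc $I_\lambda$ contributes the kernel of $c(s)A$. On any other outer arc, Lemma \ref{lemma:shadows}(a) says that $|du/dy|=q_o$ for the corresponding $o$. Changing variables from $y$ to $u$ in \eqref{eqn:inner-kernel}, we see that these arcs together contribute $c(s)B\Phi(s)$. Thus $S_X-S_Y$ and $c(s)(B+B\Phi(s))$ have the same kernel off the diagonal. Both kernels are continuous, so $S_X=c(s)(A+B\Phi(s))$.

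Finally, Lemma \ref{lemma:fourier} shows that, for $2s\notin\Z$, the operator $A$ is invertible on $C^\infty(\partial N)$ and $B=\cos(\pi s)A\,\cC$. Cancelling $c(s)A$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:functional}]
Set
\[
\Theta(s)=\det\bigl(1-\cos(\pi s)\,\cC\bigr)=\prod_{j=1}^b\ \prod_{\omega\in(2\pi/L_j)\Z}\left(1-\frac{\cos\pi s}{\cosh\pi\omega}\right).
\]
Each factor is bounded by $1+2e^{\pi|s|-\pi|\omega|}$, so $\Theta$ is entire of order at most two. For each $j$ it has a double zero at each point of $2\Z+(2\pi i/L_j)\Z$.

Compare this with Theorem \ref{thm:quoted}(b). For each $j$, the functions $\Theta(s)P_Y(s)$ and $P_Y(1-s)Z_\partial(s)$ both acquire a double zero at $n+2\pi im/L_j$ whenever the integer $n$ is non-positive or even. They have no other zeros, and both have finite order. By Hadamard's theorem,
\[
\Theta(s)P_Y(s)\doteq P_Y(1-s)Z_\partial(s).
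\]
By Lemma \ref{lemma:scattering}, the determinant in Theorem \ref{thm:quoted}(c) is $D(s)/\Theta(s)$. Therefore
\[
\frac{P_X(1-s)}{P_X(s)}\doteq\frac{D(s)P_Y(1-s)}{\Theta(s)P_Y(s)}\doteq\frac{D(s)}{Z_\partial(s)} .
\]
Now apply Theorem \ref{thm:quoted}(a).
\end{proof}

\section{Comparison of isospectral surfaces}\label{sec:separation}

Throughout this section, $N$ and $N'$ have the same length spectrum. We first compare the three factors in Theorem \ref{thm:functional}, and then the functions $J_{n,T}$.

\begin{theorem}\label{thm:boundary}
The surfaces $N$ and $N'$ are homeomorphic and have the same multiset of boundary lengths. Moreover, $D=D'$.
\end{theorem}

\begin{proof}
Since $Z=Z'$, Theorem \ref{thm:functional} gives a polynomial $Q$ such that
\[
\frac{D(s)}{Z_\partial(s)}=e^{Q(s)}\left(\frac{G(1-s)}{G(s)}\right)^{\chi-\chi'}\frac{D'(s)}{Z'_\partial(s)}\qquad(\re s>1).
\]
As $s\to+\infty$, the functions $D$, $D'$, $Z_\partial$ and $Z'_\partial$ all tend to $1$. On the other hand, $G(1-s)/G(s)$ vanishes at every positive integer. So $\chi=\chi'$. Then $e^{Q(s)}\to1$, which forces $e^Q=1$.

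If $s>1$ lies in $\frac12+\Z$, then $D(s)=D'(s)=1$, and so $Z_\partial(s)=Z'_\partial(s)$. Suppose that the multisets of boundary lengths differ. Let $L$ be the least length whose multiplicities $\mu$ and $\mu'$ differ. Then
\[
\log\frac{Z_\partial(s)}{Z'_\partial(s)}\sim\frac{2(\mu'-\mu)}{1-e^{-L}}\,e^{-sL}\qquad(s\to+\infty),
\]
which is a contradiction. So the boundary lengths agree, and hence $D=D'$. Finally, a compact connected oriented surface is determined up to homeomorphism by its Euler characteristic and its number of boundary components.
\end{proof}

\begin{proposition}\label{prop:J-equal}
We have $J_{n,T}=J'_{n,T}$ for all $n\geq1$ and $T>0$.
\end{proposition}

\begin{proof}
Put $\delta_n(s)=\tr K(s)^n-\tr K'(s)^n$. By Theorem \ref{thm:boundary} and Lemma \ref{lemma:norm}, for large real $s$,
\begin{equation}\label{eqn:logdet}
\sum_{n\geq1}\frac{(-1)^{n-1}}{n}\cos^n(\pi s)\,\delta_n(s)=0 .
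\end{equation}
Suppose that the proposition fails, and let $T$ be least such that $J_{n,T}\neq J'_{n,T}$ for some $n$. Let $\mathcal N$ be the finite non-empty set of such $n$. Choose $\varepsilon>0$ so that no tuple of orthogeodesics, on either surface, has total length in $(T,T+\varepsilon]$.

Fix $n$. In Proposition \ref{prop:traces}(b), the range $t\geq T+\varepsilon$ contributes at most $e^{-(s-2)(T+\varepsilon)}\tr K(2)^n$ for $s\geq 2$, and similarly for $N'$. So $\delta_n(s)=O(e^{-(T+\varepsilon)s})$ if $n\notin\mathcal N$. If $n\in\mathcal N$, then Proposition \ref{prop:traces}(a) gives $c_n\neq0$ and $\beta_n>0$ with $J_{n,T}(t)-J'_{n,T}(t)\sim c_n(t-T)^{\beta_n-1}$ as $t\to T$. Hence
\[
\delta_n(s)\sim c_n\Gamma(\beta_n)s^{-\beta_n}e^{-Ts}\qquad(s\to+\infty).
\]
By Lemma \ref{lemma:norm}, we also have $\sum_{n>n_0}|\delta_n(s)|=O(e^{-(T+\varepsilon)s})$ for some $n_0$.

Let $\beta$ be the least of the $\beta_n$. Multiply \eqref{eqn:logdet} by $s^\beta e^{Ts}$, and let $s\to\infty$ through $s_0+2\Z$. We get
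\[
\sum_{n\in\mathcal N,\ \beta_n=\beta}\frac{(-1)^{n-1}}{n}\,c_n\cos^n(\pi s_0)=0
\]
for every real $s_0$. This is a non-zero polynomial in $\cos(\pi s_0)$, so we have a contradiction.
\end{proof}

\section{Counting orthogeodesics}\label{sec:counting}

Write $M(\ell)$ for the number of oriented orthogeodesics of length $\ell$. In this section we prove:

\begin{theorem}\label{thm:ortho}
If $N$ and $N'$ have the same length spectrum, then $M(\ell)=M'(\ell)$ for every $\ell>0$.
\end{theorem}

Only the functions $J_{2,T}$ will be used. We begin by expanding them. A \emph{chain} is a quadruple $(o_1,o_2,\tau_1,\tau_2)\in\cO^2\times\R^2$ such that
\[
o_2^+=o_1^-+\tau_1\qquad\text{and}\qquad o_1^+=o_2^-+\tau_2 .
\]
For a fixed pair $(o_1,o_2)$, either there are no chains, or $\tau_1$ and $\tau_2$ run independently over two arithmetic progressions. We write $\ell_i,\varphi_i,q_i,\rho_i,h_i$ for the objects attached to $o_i$. By \eqref{eqn:F}, the function $J_{2,T}$ is the sum, over the chains with $\ell_1+\ell_2=T$, of the density of the pushforward of
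\begin{equation}\label{eqn:chain}
k\bigl(\tau_1+y+\varphi_1(x)\bigr)\,k\bigl(\tau_2+x+\varphi_2(y)\bigr)\,dx\,dy
\end{equation}
under $t=\rho_1(x)+\rho_2(y)$.

If either $\tau_i$ is zero, then $o_2=\bar o_1$. We call a chain \emph{trivial} if $\tau_1=\tau_2=0$. So the trivial chains are the $(o,\bar o,0,0)$, and there are exactly $M(T/2)$ of them with total length $T$.

Write $J_{2,T}=J_T^{=}+J_T^{\neq}$, where the first term collects the chains with $\ell_1=\ell_2$ and the second collects the rest. Both are real analytic near $[T,\infty)$, by the proof of Proposition \ref{prop:traces}(a). We treat them in turn.

\subsection{Equal lengths}

\begin{proposition}\label{prop:equal}
Let $T=2\ell$. Then $J_T^{=}$ extends to a real analytic function on $(0,\infty)$, and
\[
\lim_{t\to0^+}t^2J_T^{=}(t)=\frac{4\ell}{\pi^2}\,M(\ell).
\]
\end{proposition}

\begin{proof}
The continuation is obtained by making $x$ and $y$ imaginary. Put $a=e^{-\ell}$. For $\theta,\theta'\in(-\pi,\pi)$ write
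\[
x=i\theta,\qquad y=i\theta',\qquad \xi=\tan(\theta/2),\qquad\eta=\tan(\theta'/2).
\]
Then $\varphi_\ell(i\theta)=2i\arctan(a\xi)$, and
\[
q:=q_\ell(i\theta)=\frac{a(1+\xi^2)}{1+a^2\xi^2},\qquad w:=\rho_\ell(i\theta)=\log(\cosh\ell+\sinh\ell\cos\theta).
\]
Define $q'$ and $w'$ in the same way from $\theta'$, and set $t=w+w'$. A direct calculation gives
\begin{equation}\label{eqn:one-minus-E}
1-e^{-t}=1-qq'=\frac{(1-a^2)(1-a^2\xi^2\eta^2)}{(1+a^2\xi^2)(1+a^2\eta^2)} .
\end{equation}
So the region $W=\{t>0\}$ is given by $a|\xi\eta|<1$.

We check that \eqref{eqn:chain} has no poles on $W$. If $\tau\neq0$ and $\alpha$ are real, then
\begin{equation}\label{eqn:k-nonzero}
|k(\tau+i\alpha)|\leq\frac{1}{2\pi|\sinh(\tau/2)|},
\end{equation}
and this bound is summable over the non-zero terms of an arithmetic progression. If $\tau=0$, then
\begin{equation}\label{eqn:k-zero}
k\bigl(i\theta'+\varphi_\ell(i\theta)\bigr)=\frac{\sqrt{(1+\eta^2)(1+a^2\xi^2)}}{2\pi(1-a\xi\eta)} ,
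\end{equation}
which is finite on $W$. By \eqref{eqn:one-minus-E}, it is at most $C/(1-e^{-t})$ there. The same statements hold with $\theta$ and $\theta'$ exchanged. The sum over $\tau_1$ and $\tau_2$ converges uniformly in a complex neighborhood of each point of $W$. Hence $F_{o_1,o_2}(i\theta,i\theta')$ is a real analytic function on $W$.

As $|\theta|$ increases from $0$ to $\pi$, the function $w$ decreases from $\ell$ to $-\ell$. So $\hat v=\sgn(\theta)\sqrt{\ell-w}$ is an analytic coordinate on $(-\pi,\pi)$. In the resulting pair of coordinates, $W$ is the disc of radius $\sqrt{T}$ and $t=T-|\hat v|^2$. Write $F_{o_1,o_2}(i\theta,i\theta')\,d\theta\,d\theta'=\hat H(\hat v)\,d\hat v$. Near the origin, the coordinate $v$ of Proposition \ref{prop:traces} is $i\hat v$, and therefore $\hat H(\hat v)=H(i\hat v)$. Comparing with \eqref{eqn:spherical}, we conclude that $J_T^{=}$ continues analytically to $(0,T)$, and that there it is the density of the pushforward under $t$ of
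\[
\sum_{o_1,o_2}F_{o_1,o_2}(i\theta,i\theta')\,d\theta\,d\theta' ,
\]
where $o_1$ and $o_2$ run over the orthogeodesics of length $\ell$.

We now bound the non-trivial chains. We have
\[
|dw/d\theta|=e^{-w/2}\sqrt{2\cosh\ell-2\cosh w}\geq e^{-\ell/2}\sqrt{\ell^2-w^2}.
\]
On the level set of $t$, the variable $w$ runs over $[t-\ell,\ell]$, and there $(\ell+w)(\ell+t-w)\geq2\ell t$. So the pushforward of $d\theta\,d\theta'$ has density at most
\[
C\int_{t-\ell}^{\ell}\frac{dw}{\sqrt{(\ell^2-w^2)(\ell^2-(t-w)^2)}}\leq\frac{C}{\sqrt t}\int_{t-\ell}^{\ell}\frac{dw}{\sqrt{(\ell-w)(\ell+w-t)}}=O(t^{-1/2}).
\]
A non-trivial chain has at most one factor of the form \eqref{eqn:k-zero}. By \eqref{eqn:k-nonzero}, all of the non-trivial chains together contribute $O(t^{-3/2})$ as $t\to0^+$.

It remains to evaluate a trivial chain. By \eqref{eqn:k-zero}, its measure on $W$ is
\[
\frac{a\,e^{t/2}}{\pi^2}\,\frac{d\xi\,d\eta}{(1-a\xi\eta)^2}.
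\]
Put $z=a|\xi\eta|$. Using \eqref{eqn:one-minus-E} and $dq=2a(1-a^2)\xi\,d\xi/(1+a^2\xi^2)^2$, we can rewrite this as
\[
\frac{e^{t/2}}{\pi^2(1-e^{-t})^2}\,\frac{(1\pm z)^2}{4z}\,|dq\,dq'| ,
\]
where $\pm$ is the sign of $\xi\eta$. Now sum over the four quadrants and use $|dq\,dq'|=e^{-t}\,dw\,dt$. The density of the pushforward is
\begin{equation}\label{eqn:trivial}
\frac{e^{-t/2}}{\pi^2(1-e^{-t})^2}\int_{t-\ell}^{\ell}\Bigl(z+\frac1z\Bigr)dw .
\end{equation}
Since $a\xi^2=(q-a)/(1-aq)$, we have
\[
z^2=\frac{\sinh\frac{\ell-w}2\,\sinh\frac{\ell+w-t}2}{\sinh\frac{\ell+w}2\,\sinh\frac{\ell-w+t}2}.
\]
Thus $z\to1$ pointwise as $t\to0^+$, while $z\leq1$ and $1/z\leq C/\sqrt{(\ell-w)(\ell+w-t)}$. Rescale the range of integration to $[-1,1]$ and apply dominated convergence. The integral in \eqref{eqn:trivial} tends to $4\ell$. So each of the $M(\ell)$ trivial chains contributes $4\ell/\pi^2$ to the limit.
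\end{proof}

\subsection{Unequal lengths}

When $\ell_1\neq\ell_2$, the real continuation used above breaks down at $t=|\ell_1-\ell_2|$. We go around this point through the strip $\cS=\{0<\im t<\pi\}$.

\begin{proposition}\label{prop:unequal}
Suppose that $t_0>T$ is not the length of a closed geodesic. Then the germ of $J_T^{\neq}$ at $t_0$ continues to a holomorphic function on $\cS$, and this function extends holomorphically to a neighborhood of $t=0$.
\end{proposition}

The proof needs some preparation. Fix a chain with $\ell_1\neq\ell_2$. Put $a_i=e^{-\ell_i}$, and now let $\xi=\tanh(x/2)$ and $\eta=\tanh(y/2)$. By \eqref{eqn:q}, the quantity $e^{-t}$ is the rational function
\[
E=q_1q_2=\frac{a_1a_2(1-\xi^2)(1-\eta^2)}{(1-a_1^2\xi^2)(1-a_2^2\eta^2)} .
\]
By the addition formula for $\cosh$, the measure \eqref{eqn:chain} is
\begin{equation}\label{eqn:Omega}
\frac{\sqrt{a_1a_2}}{\pi^2}\,e^{t/2}\,\Omega,\qquad\text{where}\qquad\Omega=\frac{d\xi\wedge d\eta}{B_1B_2}
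\end{equation}
and
\begin{align*}
B_1&=\cosh(\tau_1/2)\,(1+a_1\xi\eta)+\sinh(\tau_1/2)\,(a_1\xi+\eta),\\
B_2&=\cosh(\tau_2/2)\,(1+a_2\xi\eta)+\sinh(\tau_2/2)\,(a_2\eta+\xi).
\end{align*}
We regard $B_1$ and $B_2$ as forms of bidegree $(1,1)$ on the complex surface $\PP^1\times\PP^1$. The curve $B_1=0$ is the graph of a M\"obius map $g_1:\xi\mapsto\eta$, and the curve $B_2=0$ is the graph of a M\"obius map $g_2:\eta\mapsto\xi$. They are given by
\begin{equation}\label{eqn:graphs}
g_1(\xi)=-\coth\frac{\tau_1+\varphi_1(x)}2,\qquad g_2(\eta)=-\coth\frac{\tau_2+\varphi_2(y)}2 .
\end{equation}
The next lemma contains all that we need from the geometry of $N$.

\begin{lemma}\label{lemma:geometry}
If $\ell_1\neq\ell_2$, then:
\begin{enumerate}
\item[(a)] $|\tau_i|>h_1+h_2$ for $i=1,2$;
\item[(b)] $g_2g_1$ is conjugate to a non-trivial element of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
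Lift $o_1$ to an arc from a point $p$ on a line $\lambda_1$ to a point $p_0$ on a line $\lambda_0$. The point $p_1=p+\tau_1$ is a lift of $o_2^+$. Lift $o_2$ to an arc which ends at $p_1$, and say that it starts at $p'$ on the line $\lambda_2$. Then $p_2=p'+\tau_2$ is a lift of $o_1^+$, so $p_2=\gamma p_0$ for some $\gamma\in\Gamma$.

The lines $\lambda_0$ and $\lambda_2$ are at different distances from $\lambda_1$. So they are distinct, and $\gamma\neq1$. Their shadows on $\lambda_1$ have centers $p$ and $p+\tau_1$ and radii $h_1$ and $h_2$. Lemma \ref{lemma:shadows}(b) now gives (a) for $i=1$. The case $i=2$ is symmetric.

For $j=0,1,2$, let $\zeta_j$ be the M\"obius coordinate on the circle at infinity which takes the values $\tanh(x/2)$ and $\coth(x/2)$ at the points of the outer and inner arcs of $\lambda_j$ lying over $p_j+x$. By Lemma \ref{lemma:shadows}(a), the point of $I_{\lambda_0}$ over $p_0+x$ projects to $p_1-\tau_1-\varphi_1(x)$. It lies in the inner arc of $\lambda_1$. So \eqref{eqn:graphs} says that $g_1=\zeta_1\zeta_0^{-1}$. In the same way, $g_2=\zeta_2\zeta_1^{-1}$. Since $\zeta_2=\zeta_0\gamma^{-1}$, we get $g_2g_1=\zeta_0\gamma^{-1}\zeta_0^{-1}$.
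\end{proof}

The function $E$ has eight points of indeterminacy. We say that the four points $(\pm a_1^{-1},\pm1)$ have type $1$, and that the four points $(\pm1,\pm a_2^{-1})$ have type $2$. At each of them, a simple zero of $E$ crosses a simple pole transversally. Let $V$ be the blow-up of $\PP^1\times\PP^1$ at these points. Then $E:V\to\PP^1$ is a morphism, and it maps each exceptional curve isomorphically onto $\PP^1$. Note that $V$ and $E$ do not depend on $\tau_1$ or $\tau_2$. Write $\cE_i$ for the union of the exceptional curves of type $i$, and $C_i$ for the strict transform of the curve $B_i=0$.

\begin{lemma}\label{lemma:fibration}
Suppose that $\ell_1\neq\ell_2$.
\begin{enumerate}
\item[(a)] The form $\Omega$ is holomorphic on $V\smallsetminus(C_1\cup C_2)$.
\item[(b)] For $i=1,2$, let $R_i$ be either $C_i$ or $\cE_i$. Let $t$ lie in $\cS\cup\{0,t_0\}$. Then the pair $(V,R_1\cup R_2)$ is a smoothly trivial fibration, via $E$, over a neighborhood of $e^{-t}$.
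\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $B_1$ vanished at a point of type $2$. Then \eqref{eqn:graphs} would give $\tau_1\pm h_1=\pm h_2$, contrary to Lemma \ref{lemma:geometry}(a). Likewise $B_2$ does not vanish at a point of type $1$. So
\begin{equation}\label{eqn:disjoint}
C_1\cap\cE_2=C_2\cap\cE_1=\cE_1\cap\cE_2=\emptyset .
\end{equation}
On $\PP^1\times\PP^1$, the only poles of $\Omega$ are along $B_1B_2=0$, because this curve has bidegree $(2,2)$. At each point that we blow up, $B_1B_2$ vanishes to order at most one. The pullback of $d\xi\wedge d\eta$ vanishes to order one along the exceptional curve. This proves (a).

For (b), note that $e^{-t}$ is either non-real, or $1$, or $e^{-t_0}$. By Ehresmann's theorem for pairs, it is enough to show that over such a value $E$ is a submersion, $R_1$ and $R_2$ are disjoint, and each $R_i$ is unramified. In view of \eqref{eqn:disjoint}, there are three things to check.

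First, we find the critical values of $E$ in $\C^\times$. There are no critical points on the exceptional curves. Elsewhere, a critical point over $\C^\times$ has $dq_1=dq_2=0$, so that $\xi,\eta\in\{0,\infty\}$. The critical values are therefore $e^{\pm\ell_1\pm\ell_2}$. They are real. They differ from $1$ because $\ell_1\neq\ell_2$, and from $e^{-t_0}$ because $t_0>T$.

Second, we find the critical values of $E$ on $C_1$; the case of $C_2$ is symmetric. Use $e^u$ as a coordinate on $C_1$, where $u=\varphi_1(x)$. On this curve $y=i\pi-\tau_1-u$. So \eqref{eqn:q} gives
\[
E|_{C_1}=\frac{\cosh\ell_1-\sinh\ell_1\cosh u}{\cosh\ell_2-\sinh\ell_2\cosh(u+\tau_1)} .
\]
The numerator vanishes at $u=\pm h_1$ and the denominator at $u=-\tau_1\pm h_2$. By Lemma \ref{lemma:geometry}(a) there is no cancellation, so this is a map of degree two. Taking a discriminant, we see that its critical values are the roots of
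\[
E^2+2\bigl(\sinh\ell_1\sinh\ell_2\cosh\tau_1-\cosh\ell_1\cosh\ell_2\bigr)E+1=0 .
\]
The expression in parentheses equals $1$ when $|\tau_1|=h_1+h_2$, so in our case it exceeds $1$. Both roots are therefore real and negative.

Third, consider a point of $C_1\cap C_2$ at which $E\in\C^\times$. By \eqref{eqn:disjoint} it is not on an exceptional curve. So it is a point $(\xi,\eta)$ with $\xi,\eta\neq\pm1$, and $\xi$ is fixed by $g_2g_1$. The forms $dx=2\,d\xi/(1-\xi^2)$ and $dy=2\,d\eta/(1-\eta^2)$ are regular and non-zero there. By \eqref{eqn:graphs} we have $g_1^*dy=-q_1\,dx$ and $g_2^*dx=-q_2\,dy$. Hence $E=q_1q_2$ is the multiplier of $g_2g_1$ at its fixed point. By Lemma \ref{lemma:geometry}(b), this multiplier is $e^{\pm\ell(\gamma)}$, where $\ell(\gamma)>0$ is the length of a closed geodesic. So it is real, and it differs from $1$ and from $e^{-t_0}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unequal}]
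There are finitely many pairs $(o_1,o_2)$ to consider, so we fix one. Let $\pi_0$ be a path which starts at $t_0$ and then stays in $\cS$, except that it may end at $0$. Since $\cS$ is simply connected, it suffices to continue the sum over $(\tau_1,\tau_2)$ along every such path.

For real $t>T$, let $\sigma_t$ be the oval $E=e^{-t}$ in the real square $(-1,1)^2$, suitably oriented. It avoids every $C_i$ and $\cE_i$. By \eqref{eqn:Omega}, a chain contributes
\begin{equation}\label{eqn:period}
\frac{\sqrt{a_1a_2}}{\pi^2}\,e^{t/2}\int_{\sigma_t}\frac{\Omega}{dt}
\end{equation}
to $J_T^{\neq}(t)$, where $\Omega/dt$ is the Gelfand--Leray form on the fiber. This is a closed one-form on the fiber, and it depends holomorphically on $t$. So any transport of $\sigma_{t_0}$ along $\pi_0$ which avoids $C_1\cup C_2$ continues \eqref{eqn:period} analytically. By Lemma \ref{lemma:fibration}, such a transport exists for each chain separately. To sum over the chains, we show that finitely many transports are enough.

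For any choice of $R_1$ and $R_2$ in Lemma \ref{lemma:fibration}(b), cover $\pi_0$ by a finite sequence of small closed discs over which the fibration is trivial. Transport $\sigma_{t_0}$ over these discs. The cycles have bounded length, and they sweep out a compact set
\[
\Sigma\subset E^{-1}(\C^\times)\smallsetminus(R_1\cup R_2).
\]
As $\tau_1\to\pm\infty$, we have
\[
2e^{-|\tau_1|/2}B_1\longrightarrow(1\pm a_1\xi)(1\pm\eta).
\]
Within $E^{-1}(\C^\times)$, this limit vanishes only on $\cE_1$. Fix a Hermitian metric on $\mathcal O(1,1)$. It follows that if $R_1=\cE_1$, then $|B_1|^{-1}\leq Ce^{-|\tau_1|/2}$ on $\Sigma$ once $|\tau_1|$ is large. The same holds for $B_2$ if $R_2=\cE_2$.

First take $(R_1,R_2)=(\cE_1,\cE_2)$. We get a number $r$ such that this one transport continues all of the chains with $|\tau_1|,|\tau_2|\geq r$. Their integrals are $O(e^{-(|\tau_1|+|\tau_2|)/2})$, uniformly on the discs, so their sum continues along $\pi_0$.

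Next, for each of the finitely many $\tau_1$ with $|\tau_1|<r$, take $(R_1,R_2)=(C_1,\cE_2)$. This transport continues the chains with that value of $\tau_1$ and with $|\tau_2|$ large. Their integrals are $O(e^{-|\tau_2|/2})$, so their sum continues as well. Do the same with the indices exchanged.

Only finitely many chains remain, and for each of them we take $(R_1,R_2)=(C_1,C_2)$.
\end{proof}

We can now finish the proof of the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:ortho}]
Let $T=2\ell$, and choose $t_0>T$ which is not the length of a closed geodesic on either surface. Set $f=J_T^{=}-J_T^{\prime\,=}$. By Proposition \ref{prop:equal}, the function $f$ is holomorphic on a union $U$ of discs of radius less than $\pi$, one centered at each point of $(0,\infty)$, and
\[
\lim_{t\to0^+}t^2f(t)=\frac{4\ell}{\pi^2}\bigl(M(\ell)-M'(\ell)\bigr).
\]
By Proposition \ref{prop:J-equal}, we have $f=J_T^{\prime\,\neq}-J_T^{\neq}$ near $t_0$. By Proposition \ref{prop:unequal}, the right-hand side continues to a function $g$ which is holomorphic on $\cS$ and near $0$. The set $U\cap\cS$ is connected, so $f=g$ on it. By continuity, $f(t)=g(t)$ for small real $t>0$. Hence $f$ is bounded as $t\to0^+$, and $M(\ell)=M'(\ell)$.
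\end{proof}

\appendix

\section{Fourier transforms}\label{app:fourier}

Here we compute the multipliers of the convolution operators $A$, $B$ and $\cC$ used in Sections \ref{sec:operator} and \ref{sec:functional}.

\begin{lemma}\label{lemma:fourier}
Let $\omega$ be real. For $\re s>0$,
\[
\int_\R e^{i\omega x}\Bigl(2\cosh\frac x2\Bigr)^{-2s}dx=\frac{\Gamma(s+i\omega)\Gamma(s-i\omega)}{\Gamma(2s)} .
\]
For $0<\re s<1/2$,
\[
\int_\R e^{i\omega x}\Bigl|2\sinh\frac x2\Bigr|^{-2s}dx=\frac{\cosh\pi\omega}{\cos\pi s}\cdot\frac{\Gamma(s+i\omega)\Gamma(s-i\omega)}{\Gamma(2s)} .
\]
Finally, $\int_\R e^{i\omega x}k(x)\,dx=1/\cosh\pi\omega$.
\end{lemma}

\begin{proof}
The substitution $w=e^x$ turns the first integral into the beta integral
\[
\int_0^\infty w^{s+i\omega-1}(1+w)^{-2s}\,dw .
\]
Taking $s=1/2$ gives the formula for $k$. In the second integral, treat the two half-lines separately and substitute $w=e^{-|x|}$. The result is
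\[
\Gamma(1-2s)\left(\frac{\Gamma(s+i\omega)}{\Gamma(1-s+i\omega)}+\frac{\Gamma(s-i\omega)}{\Gamma(1-s-i\omega)}\right).
\]
By the reflection formula, the sum in parentheses is $\frac2\pi\Gamma(s+i\omega)\Gamma(s-i\omega)\sin(\pi s)\cosh(\pi\omega)$, and $\Gamma(1-2s)=\pi/(\Gamma(2s)\sin2\pi s)$.
\end{proof}

\end{document}
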